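\documentclass[11pt]{amsart}
\usepackage{amssymb}
\title{A generic surface is determined by its heat invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\begin{abstract}
We prove that a generic smooth Riemannian metric on a closed surface is determined up to isometry, among all closed surfaces, by the sequence of its integrated heat invariants. The same holds for a generic metric in any conformal class. The exceptional metrics are nevertheless dense, and they occur in families of arbitrarily large dimension. The proof rests on explicit formulas for the second and third variations of all the heat invariants.
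\end{abstract}
\maketitle

\section{Introduction and main results}
Let $M$ be a closed connected surface, orientable or not, with a smooth Riemannian metric $g$. Denote by $\Delta$ the nonnegative Laplacian, by $\lambda_i$ its eigenvalues and by $K$ the Gaussian curvature. As $t\to0^+$,
\begin{equation}
\sum_i e^{-t\lambda_i}\sim\sum_{j=0}^\infty a_j(g)\,t^{j-1}.
\end{equation}
The numbers $a_j(g)$ are the (integrated) {\it heat invariants}. Each is the integral of a universal polynomial of weight $2j$ in $K$ and its covariant derivatives, where $K$ has weight $2$ and a derivative has weight $1$ ([G1]). For example,
$$a_0=\frac{\operatorname{Area}(M)}{4\pi},\qquad a_1=\frac{\chi(M)}6,\qquad a_2=\frac1{60\pi}\int_MK^2 .$$

Polterovich [P1] derived closed formulas for all heat invariants of a surface from the commutator expansion of Agmon and Kannai [AK], and extended them to every dimension in [P2]. Such formulas are wanted because of the geometry which the invariants encode. The first few of them recognize constant curvature in low dimensions ([Ta]). Their leading terms ([G2]) control Sobolev norms of the curvature. This is a main ingredient in the compactness of isospectral surfaces ([OPS]), and compactness is now also known in dimension three ([LWZ]).

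The present paper asks how much the whole sequence knows. One might expect it to know little. The invariants are local, so they do not see closed geodesics and cannot tell apart two coverings of the same degree. For Schr\"odinger operators on a circle they are preserved by all the KdV flows ([MM]). Our main result is that for a typical surface they know everything.

Throughout, $\cX$ denotes either the space of all smooth metrics on $M$ or an arbitrary conformal class of such metrics, with the $C^\infty$ topology. It is completely metrizable.

\begin{theorem}\label{main}
There is a residual set $\mathcal R\subset\cX$ with the following property. If $g\in\mathcal R$ and $(M',g')$ is any closed smooth Riemannian surface, connected or not, such that $a_j(g')=a_j(g)$ for all $j\ge0$, then $(M',g')$ is isometric to $(M,g)$.
\end{theorem}

Nothing is assumed about the topology, curvature or genericity of $(M',g')$. The word ``residual'' cannot be replaced by ``open and dense'':

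\begin{theorem}\label{flex}
Let $d\ge1$. Every nonempty open subset of $\cX$ contains a compact set of topological dimension at least $d$ whose members are pairwise non-isometric and have the same heat invariants.
\end{theorem}

A metric in $\mathcal R$ is in particular determined by its eigenvalues, although the theorem uses much less than the spectrum. Earlier uniqueness results for large classes of metrics use closed geodesics and restrict the competing metric. Wolpert [Wo] proved that a generic hyperbolic surface is determined by its spectrum among hyperbolic surfaces. In variable negative curvature there are the deformation rigidity theorem [GK] and the recent local rigidity results of [DDRO] (see also [DK]). We refer to [DH] and [Ze] for surveys. Our argument is specific to dimension two. It does not exhibit an individual metric in $\mathcal R$ and says nothing about real analytic metrics.

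Let us describe the method. We add to a metric a tiny oscillation $v$ of frequency $1/h$, made of Gaussian beams along crossing geodesics and of wave packets at the crossings. In section 2 we show that to each polynomial $p$ there corresponds a combination of heat invariants whose quadratic part is essentially $\langle p(h^2\Delta)v,v\rangle$. If $p\ge0$ vanishes to high order at the frequencies used, the quadratic part disappears and the cubic part becomes visible. Any metric with the same heat invariants must then carry oscillations of the same energy whose triple products are at least as large (section 4). On a surface, crossing beams nearly maximize these products (section 3). Hence the other surface contains geodesics crossing at the same angles, and the Gauss--Bonnet formula converts angles into curvature (section 5). The theorems are proved in sections 6 and 7. The Appendix tests the variation formulas against $a_2$.

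Several ideas come from elsewhere. Integrals over simplices for the perturbed heat trace appear in [BS] and [BV], and the positivity of the quadratic term was exploited in [SZ]. The circumradius in section 4 is the anomalous threshold of the triangle diagram ([KSW]). Section 3 adapts the bilinear virial identities of [PV]; for bilinear estimates on surfaces see [BGT] and [GHT]. Nonlinear interactions of waves were used to detect crossing geodesics, in a different problem, in [KLU].

We use the semiclassical calculus of [Zw]. The Sobolev spaces defined with $h\nabla$ are denoted by $H^s_h$, so that $\|f\|_\infty\le Ch^{-1}\|f\|_{H^2_h}$ and $\|f\|_4\le Ch^{-1/2}\|f\|_{H^1_h}$. Norms without a subscript are $L^2$ norms.

\section{Variations of the heat invariants}
For $j\ge2$ we normalize the invariants by
$$A_j=\frac{(-1)^j\,8\pi\,(j-2)!}{\beta_j}\,a_j,\qquad \beta_j=\int_0^1s^j(1-s)^j\,ds=\frac{(j!)^2}{(2j+1)!}.$$
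For a real function $v$ let $A^{(m)}_j(v)$ be the term of degree $m$ in the Taylor expansion of $A_j((1+v)g)$. It is the integral of a sum of contractions, of total weight $2j$, of $m$ factors $\nabla^kv$ and some factors $\nabla^lK$.

Write the heat kernel of $g$ near the diagonal as
$$(4\pi t)^{-1}e^{-d(x,y)^2/4t}\sum_k t^kH_k(x,y).$$
Let $\Theta(x,y)$ be the area density and $\Delta^\flat_x$ the nonnegative Euclidean Laplacian in normal coordinates centered at $x$. Put $E_{kl}=H_kH_l\Theta$, so that $E_{00}=1$. With $z^{\underline n}=z(z-1)\cdots(z-n+1)$, let
$$\pi_{kl}(j)=\frac{j^{\underline{k+l}}\,(2j+1)^{\underline{k+l}}}{j^{\underline k}\,j^{\underline l}} .$$
Finally, on the simplex $T=\{s_1+s_2+s_3=1,\ s_i\ge0\}$ with measure $ds=ds_1ds_2$, put $q(s)=\lambda_1s_2s_3+\lambda_2s_1s_3+\lambda_3s_1s_2$.

\begin{theorem}\label{var}
{\em (a)} Each $\pi_{kl}$ is a polynomial of degree $k+l$, and
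$$A_j^{(2)}(v)=\sum_{k+l\le j}(-1)^{k+l}\pi_{kl}(j)\int v(x)\,\bigl[(\Delta_x^\flat)^{j-k-l}\bigl(E_{kl}(x,\cdot)v\bigr)\bigr](x)\,dx .$$
{\em (b)} Up to terms containing the curvature of $g$,
$$A^{(3)}_j(v)=\int\tau_j(\Delta_1,\Delta_2,\Delta_3)(v\cdot v\cdot v),\qquad \tau_j(\lambda_1,\lambda_2,\lambda_3)=-\frac{2(j+1)}{3\beta_j}\int_Tq^j\,ds,$$
where $\Delta_i$ acts on the $i$-th factor.
\end{theorem}

\noindent{\bf Proof.}
The factor $j^{\underline{k+l}}$ is divisible by $j^{\underline{\max(k,l)}}$. The product $(2j+1)^{\underline{k+l}}$ contains $\lfloor(k+l)/2\rfloor$ of the factors $2j,2j-2,\dots$, so it is divisible by $j^{\underline{\min(k,l)}}$. Thus $\pi_{kl}$ is a polynomial.

Let $T_m(t)$ and $S_m(t)$ be the terms of degree $m\ge2$ in $\tr e^{-t\Delta_{(1+v)g}}$ and in $\tr e^{-t(\Delta-v)}$. Replace $v$ by $rv$, differentiate the traces in $r$, and use
$$(\Delta_{(1+v)g}-\zeta)^{-1}(1+v)^{-1}=(\Delta-\zeta-\zeta v)^{-1}.$$
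With $R=(\Delta-\zeta)^{-1}$ and a suitably oriented contour around $[0,\infty)$ we get
$$T_m=\frac{t}{2\pi i\,m}\int\zeta^me^{-t\zeta}\tr(vR)^m\,d\zeta,\qquad S_m=\frac{t}{2\pi i\,m}\int e^{-t\zeta}\tr(vR)^m\,d\zeta .$$
Hence $T_m=t(-\partial_t)^m(S_m/t)$. Heat expansions may be differentiated in $t$ and in parameters, so it is enough to expand $S_2$ and $S_3$.

By Duhamel's formula, $S_2=\frac{t^2}2\int_0^1\tr(ve^{-st\Delta}ve^{-(1-s)t\Delta})\,ds$. The product of the two heat kernels is $(4\pi t)^{-1}$ times the Euclidean heat kernel at time $s(1-s)t$, times $\sum t^{k+l}s^k(1-s)^lH_kH_l$. Integrating first in $y$, in normal coordinates at $x$, and then in $s$, we find
$$\frac{8\pi S_2}t\sim\sum_{i,k,l}(-1)^it^{i+k+l}\frac{(i+k)!\,(i+l)!}{i!\,(2i+k+l+1)!}\int v\,(\Delta^\flat_x)^i(E_{kl}v)\,dx .$$
For $j=i+k+l$ the fraction equals $\pi_{kl}(j)\beta_j/j!$. Applying $t\partial_t^2$ proves (a).

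Modulo curvature terms, integration by parts reduces any natural trilinear form to a polynomial in $\Delta_1,\Delta_2,\Delta_3$, and this polynomial can be computed in the flat case. There
$$S_3=\frac{t^3}3\int_T\tr(ve^{-s_1t\Delta}ve^{-s_2t\Delta}ve^{-s_3t\Delta})\,ds .$$
On three exponentials with frequencies $\xi_1+\xi_2+\xi_3=0$, $|\xi_i|^2=\lambda_i$, a Gaussian integration gives the multiplier $\frac{t^2}{12\pi}\int_Te^{-tq}\,ds$. Dividing by $t$ and applying $-t\partial_t^3$ proves (b). \qed

\medskip
The next lemma is a form of the estimates in [OPS].

\begin{lemma}\label{crude}
Let $g=e^u\hat g$, where $\hat g$ ranges over a $C^\infty$-compact set of metrics on a closed surface and $\|u\|_{C^2}\le\Lambda$. For $j\ge3$, with constants independent of $u$ and $\hat g$,
$$|A_j(g)-\langle\Delta_g^ju,u\rangle_g|\le C(1+\|u\|^2_{H^{j-1}}),$$
$$|A_j(g)|\le C(1+\|u\|_{H^j}^2),\qquad \|u\|_{H^j}^2\le C\Bigl(1+\sum_{3\le i\le j}|A_i(g)|\Bigr).$$
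\end{lemma}

\noindent{\bf Proof.}
Integrating by parts, $A_j$ is a multiple of $\langle\Delta^{j-2}K,K\rangle$ plus integrals of products of at least three curvature factors. The multiple is $4$, by Theorem \ref{var}(a) for a flat metric. Each product contains at most $2(j-3)$ derivatives, and we may assume that no factor has more than $j-3$. Since $K$ is bounded, the interpolation inequality ([Ha], \S12)
$$\|\nabla^kK\|_{2s/k}\le C\|K\|_\infty^{1-k/s}\|\nabla^sK\|^{k/s}$$
bounds these integrals by $C(1+\|\nabla^{j-3}K\|^2)$. By Moser's product estimates this is at most $C(1+\|u\|^2_{H^{j-1}})$.

Next, $\Delta_gu=2K-2\hat Ke^{-u}$. Therefore $\langle\Delta_g^ju,u\rangle-4\langle\Delta_g^{j-2}K,K\rangle$ obeys the same bound, once $j-1$ derivatives in the cross term are put on $\hat Ke^{-u}$. This is the first inequality. Moser's estimates also show that $\langle\Delta_g^ju,u\rangle$ is comparable with $\|u\|^2_{H^j}$ up to an error $C(1+\|u\|^2_{H^{j-1}})$. The other two inequalities follow, the last by induction on $j$. \qed

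\medskip
For a polynomial $p=\sum_{j\ge2}p_j\lambda^j$ and $h>0$ put
$$A_p=\sum p_jh^{2j}A_j,\qquad A_p^{(m)}=\sum p_jh^{2j}A_j^{(m)},\qquad \tau_p=\sum p_j\tau_j .$$
Because the $\pi_{kl}$ are polynomials, $A_p^{(2)}$ depends on $p$ only through its derivatives. The following consequence is the key to the paper.

\begin{lemma}\label{pos}
Let $0<\theta<1$, and let $g=g_h$ be metrics which, in a fixed finite atlas, are uniformly positive and satisfy $|\partial^\alpha g|\le C_\alpha h^{-(1-\theta)|\alpha|}$. Let $Z$ be a nonzero real polynomial with $Z(0)=0$. Let $p=Z^{2L}p_0$ have degree $d$, where $p_0$ is a polynomial positive on $[0,\infty)$. Then
$$\bigl|A_p^{(2)}(v)-\langle p(h^2\Delta)v,v\rangle\bigr|\le Ch^{\theta/2}\bigl(\langle p(h^2\Delta)v,v\rangle+h^{\theta L/2}\|v\|^2_{H^d_h}\bigr).$$
\end{lemma}

\noindent{\bf Proof.}
In a chart, consider differential operators with semiclassical symbols $\sum_kh^k\sigma_k(x,\xi)$, where the coefficients of $\sigma_k$ involve at most $k$ derivatives of $g$ in total. Then $h^k\sigma_k$ has coefficients $O(h^{\theta k})$, and so do its $h\partial_x$-derivatives. Say that the operator has {\it index} $m$ if $\sigma_k$ is divisible by $Z(|\xi|_g^2)^{m-2k}$ whenever $2k<m$. In the composition formula each power of $h$ comes with one $\xi$-derivative and one $x$-derivative. Hence indices add under composition, and $p(h^2\Delta)$ has index $2L$.

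By Theorem \ref{var}(a), $A^{(2)}_p(v)=\langle Qv,v\rangle$, where
$$Qv(x)=\sum_{k,l}(-h^2)^{n}\bigl[p_{kl}(h^2\Delta^\flat_x)(E_{kl}v)\bigr](x),\qquad n=k+l .$$
For $n\le L$ the polynomial $p_{kl}=\lambda^{-n}\pi_{kl}(\lambda\partial_\lambda)p$ is divisible by $Z^{2L-2n}$. When we expand $E_{kl}$ and pass from normal to fixed coordinates, each further power of $h$ comes with at most two $\xi$-derivatives. Thus $Q$ has index $2L$, and its leading term is $p(|\xi|^2_g)$.

Multiply $Q-p(h^2\Delta)$ by a function from a partition of unity. If its lowest term is $h^kZ^{2L-2k}b_k$ with $k<L$, subtract
$$h^kZ(h^2\Delta)^{L-k}\,b_k(x,hD)\,Z(h^2\Delta)^{L-k},$$
which again has index $2L$, and repeat. We obtain a sum of such operators with $1\le k<L$, and a remainder of order $2d$ with coefficients $O(h^{\theta L})$.

The order of $b_k$ is at most $2d-2(2L-2k)\deg Z$. Put $z(\lambda)=Z(\lambda)(1+\lambda)^{-\deg Z}$, and let $\nu$ be the spectral measure of $v$ for $h^2\Delta$. The quadratic form of the $k$-th operator (or of the remainder, for $k=L$) is bounded by
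$$Ch^{\theta k}\int z^{2L-2k}(1+\lambda)^d\,d\nu .$$
By Young's inequality $h^{\theta k}z^{2L-2k}\le h^{\theta/2}(z^{2L}+h^{\theta L/2})$. Since $z^{2L}(1+\lambda)^d\le Cp$ on $[0,\infty)$, the lemma follows. \qed

\section{Products of quasimodes}
In this section $g_h=e^{u_h}\hat g_h$ is a sequence of metrics on a closed surface $\Sigma$, with $h\to0$. We assume that $\hat g_h$ converges in $C^\infty$, that $u_h$ converges in $C^{19}$, and that $h^{|\alpha|}\partial^\alpha u_h$ is bounded for every $\alpha$. Geodesics and angles refer to the limit metric. We pass to subsequences freely.

\begin{definition}
A {\it quasimode} of frequency $\omega>0$ is a sequence of real functions $w=w_h$ such that $w$ and $Dw=(2\omega h)^{-1}(h^2\Delta_{g_h}-\omega^2)w$ are bounded in every $H^s_h$. For $W>0$ its {\it energy} is
$$\cE_W(w)=\lim\Bigl(\frac W2\|w\|^2+\frac1{2W}\|Dw\|^2\Bigr).$$
\end{definition}

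The projection to the spectral interval $[k,k+1]$ of $\sqrt\Delta$ has norm $O(k^{1/8})$ from $L^2$ to $L^4$ and $O(k^{1/2})$ from $L^2$ to $L^\infty$. This holds uniformly for metrics bounded in $C^2$ ([So], [Sm]). Summing over $k$, we get for a quasimode
\begin{equation}\label{sogge}
\|w\|_4\le Ch^{-1/8},\qquad\|w\|_\infty\le Ch^{-1/2}.
\end{equation}

For $\alpha\in H^1(\R)$ put $\cE_W(\alpha)=\frac1{2W}\int(\alpha'^2+W^2\alpha^2)\,dt$. This squared norm has reproducing kernel $e^{-W|t-t'|}$. Hence $\cE_W(\alpha)=1$ implies the sharp inequalities
\begin{equation}\label{env}
\alpha(t)^2\le1,\qquad\alpha(t)^2+\alpha(t')^2\le1+e^{-W|t-t'|}.
\end{equation}
Fix a small length $\delta_0$ such that two geodesic segments of this length cross at most once. A {\it ray} is a pair $(\gamma,\alpha)$, where $\gamma$ is such a segment, parametrized by arc length, and $\alpha\in H_0^1[0,\delta_0]$ has $\cE_W(\alpha)=1$. It defines the measure $\alpha(t)^2dt$ along $\dot\gamma$ in the unit tangent bundle $S\Sigma$. We regard the semiclassical measure $\mu$ of a quasimode as a measure on $S\Sigma$.

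\begin{lemma}\label{rays}
The measure $\mu$ is an integral of rays with respect to a positive measure $\pi$, invariant under reversal of direction, of total mass $|\pi|\le(1+CW^{-2})\cE_W(w)$. The constant is uniform for limit metrics in a bounded class of $C^{19}$.
\end{lemma}

\noindent{\bf Proof.}
Let $X$ generate the geodesic flow. Computing $h^{-1}\langle[h^2\Delta,\Op\chi]w,w\rangle$ in two ways gives $|\int X\chi\,d\mu|\le2\lim\|Dw\|\cdot\|\chi\|_{L^2(\mu)}$. So $X\mu=m\mu$ with $\|m\|_{L^2(\mu)}\le2\lim\|Dw\|$.

Take a partition $\sum\chi_i^2=1$ subordinate to flow boxes of length $\delta_0$. In the $i$-th box, $\chi_i^2\mu$ disintegrates into measures $\alpha^2dt$ on orbit segments, with $\alpha'=(X\chi_i/\chi_i+m/2)\alpha$. The total integral of $\alpha'^2$ equals $\int(m^2/4+\sum|X\chi_i|^2)\,d\mu$, because $\sum\chi_iX\chi_i=0$. Normalize each $\alpha$ to obtain $\pi$. Since $w$ is real, $\mu$ is invariant under reversal, and we may symmetrize $\pi$. \qed

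\medskip
For two rays and $0<\varphi<\pi/2$, put $\iota_\varphi=\alpha_1(t_1)^2\alpha_2(t_2)^2$ if $\gamma_1(t_1)=\gamma_2(t_2)$ and the unoriented lines meet there at the angle $\varphi$. Put $\iota_\varphi=0$ otherwise. For two quasimodes define
$$I_\varphi(w_1,w_2)=\iint\iota_\varphi\,d\pi_1d\pi_2,\qquad\text{so that}\quad\sum_\varphi I_\varphi(w_1,w_2)\le|\pi_1||\pi_2|.$$
We also define a measure $\mu_1\boxtimes\mu_2$ on pairs of non-parallel unit vectors with a common base point. Each pair of crossing rays contributes the mass $\alpha_1(t_1)^2\alpha_2(t_2)^2/\sin\varphi$ at $(\dot\gamma_1(t_1),\dot\gamma_2(t_2))$, and we integrate against $d\pi_1d\pi_2$.

\begin{lemma}\label{four}
Let $\xi_1,\xi_2$ be non-parallel covectors at one point, with $|\xi_i|=\omega_i$. If the real symbols $p_i,p_i'$ are supported in a small neighborhood of $\xi_i$, then
$$\int\Op(p_1)w_1\,\overline{\Op(p_1')w_1}\,\Op(p_2)w_2\,\overline{\Op(p_2')w_2}\ \longrightarrow\ \int p_1p_1'p_2p_2'\,d(\mu_1\boxtimes\mu_2).$$
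\end{lemma}

\noindent{\bf Proof.}
Use isothermal coordinates $g_h=b_h|dx|^2$, with $b_h$ extended to a bounded, uniformly Lipschitz function on $\R^2$. Call $f$ a {\it piece of type $i$} if it is bounded in $L^2(\R^2)$, its semiclassical Fourier transform is supported in a small ball $B_i$ about $\xi_i$, and $(h^2\Delta_{\R^2}-\omega_i^2b_h)f=O_{L^2}(h)$. By \eqref{sogge}, errors which are $O(h)$ in $H^1_h$ do not affect the limit. So we may replace the four factors by pieces $f_1,f_1',f_2,f_2'$ and absorb the area density in one of them. If $f$ is a piece, so are $h\partial f$ and $f(\cdot+hy)$, the latter with constants $O(1+|y|)$.

For two pieces of the same type consider the current $J=\bar f'\,h\nabla f-f\,h\nabla\bar f'$. The equation gives $|\dv J|\le(|f|+|f'|)\,r$ with $r$ bounded in $L^2$. Let $e$ be a unit vector parallel to no element of $B_1\cup B_2$, and $n$ a unit normal to $e$. By the divergence theorem, the integral of $J\cdot n$ over any line of direction $e$ is bounded.

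As a sesquilinear multiplier, $J\cdot n$ has the symbol $i(\xi+\xi')\cdot n$, which does not vanish on $B_i\times B_i$. There its reciprocal is the Fourier transform of a Schwartz function. Hence $f\bar f'$ is an integral, with Schwartz weight, of the expressions $J\cdot n$ formed from $f(\cdot+hy)$ and $f'(\cdot+hy')$. Consequently every piece satisfies
\begin{equation}\label{line}
\int_\R|f(x+se)|^2\,ds\le C .
\end{equation}

Let $J_1,J_2$ be currents of types $1$ and $2$, and put $Q(z)=\int J_1(x)\times J_2(x+z)\,dx$. Integration by parts gives
\begin{equation}\label{virial}
\pm\partial_eQ(z)=\int\bigl[(J_1\cdot n)(x)\dv J_2(x+z)+\dv J_1(x)\,(J_2\cdot n)(x+z)\bigr]dx .
\end{equation}
Integrating along $z+\R e$ and using \eqref{line}, we see that $Q$ is bounded. The symbol $(\xi_1+\xi_1')\times(\xi_2+\xi_2')$ of $J_1\times J_2$ does not vanish on $B_1^2\times B_2^2$. So, as above,
$$G(z)=\int(f_1\bar f_1')(x)\,(f_2\bar f_2')(x+z)\,dx$$
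is an integral of functions like $Q(z)$ with Schwartz weight. In particular $\int|f_1(x)f_2(x+z)|^2dx\le C$ for all pieces and all $z$.

Now integrate \eqref{virial} from $0$ to $se$. Up to exchanging the types, each term is bounded by an expression of the form
$$\Bigl(\int_0^s\!\!\int r(x)^2|f_2(x+s'e)|^2\,dx\,ds'\Bigr)^{1/2}\Bigl(\int_0^s\!\!\int|f_1(x)f_2'(x+s'e)|^2\,dx\,ds'\Bigr)^{1/2}\le Cs^{1/2}.$$
Thus $|G(se)-G(0)|\le Cs^{1/2}$, uniformly in $h$ and for $e$ in an open sector.

Let $\rho_\delta$ be an approximate identity supported in that sector. Then $\lim_hG(0)=\lim_\delta\lim_h\int G\rho_\delta$. The inner limit is the integral of $\rho_\delta(x_2-x_1)$ against the product of the two weak limits. By Lemma \ref{rays} it is an integral over pairs of rays. For each pair, the integral in $(t_1,t_2)$ is bounded uniformly in $\delta$ and tends to the contribution of that pair to $\mu_1\boxtimes\mu_2$. Dominated convergence completes the proof. \qed

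\begin{proposition}\label{cross}
Let $\omega_1,\omega_2,\omega_3$ be the sides of an acute triangle. Let $\varphi$ be the angle opposite $\omega_3$, and suppose that the angles $\psi_i$ between $\omega_i$ and $\omega_3$ exceed $\pi/4$. Put $\varphi_i^*=\pi-2\psi_i$. Let $w_1,w_2$ be quasimodes of frequencies $\omega_1,\omega_2$. Let $w_3$ be bounded in every $H^s_h$, with $\|(h^2\Delta-\omega_3^2)w_3\|=O(h^{1/3})$. Then
$$\limsup\Bigl|\int w_1w_2w_3\Bigr|^2\le\limsup\|w_3\|^2\Bigl(\frac{I_\varphi(w_1,w_2)}{2\sin\varphi}+C\sqrt{I_{\varphi_1^*}(w_1,w_1)\,I_{\varphi_2^*}(w_2,w_2)}\Bigr),$$
where $C$ is locally uniform in the triangle.
\end{proposition}

\noindent{\bf Proof.}
Take nonnegative symbols $p_i$, with supports of diameter $\delta$ and of bounded overlap, whose sum is $1$ near $\{|\xi|=\omega_1\}$. Take similar $p_j'$ for $\omega_2$. Put $f_i=\Op(p_i)w_1$ and $f'_j=\Op(p'_j)w_2$. By ellipticity $w_1=\sum f_i+O(h)$ and $w_2=\sum f_j'+O(h)$, and these errors are negligible by \eqref{sogge}.

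Since $\|w_1w_2\|=O(h^{-1/4})$, we may also microlocalize $w_3$ within distance $\delta$ of $\{|\xi|=\omega_3\}$. Then only those pairs $(i,j)$ contribute whose supports contain covectors with $|\xi_1+\xi_2|=\omega_3+O(\delta)$. It remains to estimate $\|\sum f_if_j'\|^2$, the sum being over these pairs.

Two circles meet in two points. So the product of $f_if_j'$ with $\overline{f_{k}f'_{l}}$ has negligible integral unless one of two cases occurs.

In the first case $(k,l)$ is within $O(\delta)$ of $(i,j)$. By Lemma \ref{four}, such terms contribute at most the $\mu_1\boxtimes\mu_2$-measure of the pairs with oriented angle $\pi-\varphi+O(\delta)$. By the symmetry under reversal, this tends to $I_\varphi/(2\sin\varphi)$ as $\delta\to0$.

In the second case $(k,l)$ is within $O(\delta)$ of the mirror image of $(i,j)$ in the line of $\xi_1+\xi_2$. The term is then at most $\|f_if_k\|\,\|f'_jf'_l\|$, and the angles within these two pairs are $2\psi_1+O(\delta)$ and $2\psi_2+O(\delta)$. Each pair $(i,k)$ and each pair $(j,l)$ occurs boundedly often. Apply the Cauchy--Schwarz inequality and Lemma \ref{four}, and let $\delta\to0$. \qed

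\section{Triple products are controlled by the heat invariants}
\begin{definition}
A {\it bounded class} $\cB$ is a set of smooth metrics $e^u\hat g$ on a closed surface $\Sigma$, with $\hat g$ in a $C^\infty$-compact set and $u$ bounded in $C^{20}$. We denote by $\cP(\cB)$ the set of metrics in $\cX$ which have the same heat invariants as some member of $\cB$.
\end{definition}

Fix $g_0\in\cX$. A {\it system of beams} on $(M,g_0)$ consists of finitely many short oriented geodesic segments $\gamma_a$, envelopes $\alpha_a\in C_c^\infty$ along them, frequencies $\omega_a$, and a set of {\it edges} $c=\{a,b\}$. For each edge, $\gamma_a$ and $\gamma_b$ must cross at an oriented angle $\varphi_c\in(0,\pi/3)$, and both envelopes must be positive at the crossing. We put $\omega_c=|\omega_a-e^{i\varphi_c}\omega_b|$.

Call a triple of frequencies {\it pure} if it consists of three beam frequencies, and {\it mixed} if it consists of two beam frequencies and one edge frequency. Repetitions are allowed. We require the following.

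\begin{itemize}
\item[(F1)] All the frequencies $\omega_a,\omega_c$ are distinct.
\item[(F2)] Every pure or mixed triple forms an acute triangle, and in a mixed triple the angles adjacent to $\omega_c$ exceed $\pi/4$. The circumradii satisfy $\max\omega^2<4R^2_{\rm mixed}<4R^2_{\rm pure}<3/2$.
\item[(F3)] Different pure triples have different circumradii. For each edge $c=\{a,b\}$, the circumradius of $(\omega_a,\omega_b,\omega_c)$ differs from that of every other mixed triple.
\item[(F4)] For each $a$, the angles between the sides $\omega_a$ and $\omega_c$ in the triangles $(\omega_a,\omega_b,\omega_c)$, $c=\{a,b\}$, are distinct.
\end{itemize}

For given angles $\varphi_c$ these conditions hold for generic $\omega_a$ close to $1$. Indeed, (F2) holds when all $\omega_a=1$. Each of the other conditions excludes the zero set of an analytic function which does not vanish identically. This needs checking only for the second part of (F3). Suppose that $(\omega_{a'},\omega_{b'},\omega_{c'})$ had identically the same circumradius as $(\omega_a,\omega_b,\omega_c)$. Then
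$$4\omega_{a'}^2\omega_{b'}^2\omega_{c'}^2\sin^2\varphi_c=\omega_c^2\bigl(4\omega_{a'}^2\omega_{b'}^2-(\omega_{a'}^2+\omega_{b'}^2-\omega_{c'}^2)^2\bigr).$$
The quadratic form $\omega_c^2$ is irreducible over $\R$, so $c'=c$. Then $\omega_c^2=\omega_{a'}^2+\omega_{b'}^2\mp2\omega_{a'}\omega_{b'}\cos\varphi_c$, whence $\{a',b'\}=\{a,b\}$.

Let $Z(\lambda)=\lambda\prod(\lambda-\omega^2)$, the product being over all beam and edge frequencies. We write $\tau_p(a,b,c)$ for $\tau_p(\omega_a^2,\omega_b^2,\omega_c^2)$.

\begin{lemma}\label{poly}
Given an edge $c=\{a,b\}$, an integer $L$ and $\delta>0$, there is a polynomial $p=Z^{2L}p_0$ with $p_0>0$ on $[0,\infty)$ such that $\tau_p=0$ at all pure triples, $|\tau_p(a,b,c)+1|\le\delta$, and $|\tau_p|\le\delta$ at all other mixed triples.
\end{lemma}

\noindent{\bf Proof.}
Write $p(\lambda)=\int_0^1\Psi(s(1-s)\lambda)\,ds$. Checking on monomials, we have
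$$\Psi(\lambda/4)=\frac2\pi\int_0^{\pi/2}(p+2\lambda p')(\lambda\sin^2\phi)\,d\phi,\qquad\tau_p=-\frac23\int_T(\lambda\Psi)'(q(s))\,ds .$$
If the $\lambda_i$ are the squared sides of a triangle with circumcenter $0$ and vertices $x_i$, then $q(s)=R^2-|\sum s_ix_i|^2$. So the values of $\tau_p$ at our triples extend to continuous functionals of $p\in C^2[0,3/2]$. On the boundary of $T$ we have $q\le\max\lambda_i/4$. If $\Psi$ vanishes on $[0,\max\lambda_i/4]$ and the triangle is acute, polar coordinates about the circumcenter give
$$\tau_p=-\frac{\pi R^2\,\Psi(R^2)}{3\,\mathrm{area}} .$$

Number the triple $(a,b,c)$ by $0$ and the pure triples by $i\ge1$. By (F2) and (F3) there are smooth bumps $\Psi_i\ge0$, supported close to $R_i^2$, for which $\tau$ equals $-1$ at the $i$-th triple and $0$ at every other pure or mixed triple. The corresponding functions $p$ vanish near the zeros of $Z$. So they have the form $Z^{2L}\phi_i$ with $\phi_i\ge0$ smooth on $[0,2]$. Since $R_0<R_i$, the function $\phi_0$ has a positive lower bound on the supports of the other $\phi_i$.

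For small $\kappa>0$ take polynomials $\tilde\phi_i$ within $\kappa^2$ of $\phi_i$ in $C^2[0,2]$, and put
$$p_0=\kappa+\tilde\phi_0+\sum_{i\ge1}t_i\tilde\phi_i+(4\lambda/7)^n .$$
Choose $n$ so large that the last term has norm at most $\kappa$ in $C^2[0,3/2]$ and dominates the others on $[2,\infty)$ whenever $|t_i|\le1$. The vanishing of $\tau_p$ at the pure triples is a linear system for $t$, with matrix $-I+O(\kappa^2)$ and right side $O(\kappa)$. Hence $t=O(\kappa)$. Then $p_0>0$ on $[0,2]$ as well, and the mixed values are correct up to $O(\kappa)$. \qed

\begin{proposition}\label{transfer}
Suppose that $\cP(\cB)$ is dense in a neighborhood of $g_0$. Let $0<\eta<1/10$. Fix the set of beams and edges, and let the angles and frequencies range over a compact set on which {\em (F1)--(F3)} hold. Then there is $W_0$ with the following property.

For every such system with $\cE_{W_a}(\alpha_a)=1$ and $W_a\ge W_0$, there are a sequence of metrics $g'_h\in\cB$ as in section $3$, quasimodes $w'_a$ of frequencies $\omega_a$, and real functions $w'_c$ bounded in every $H^s_h$, such that
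$$\cE_{W_a}(w_a')\le1+\eta,\qquad\limsup\|w'_c\|^2\le1+\eta,\qquad\|(h^2\Delta-\omega_c^2)w'_c\|=O(h^{1/3}),$$
and for each edge $c=\{a,b\}$, with the envelopes evaluated at the crossing,
\begin{equation}\label{triple}
\liminf\int w_a'w_b'w_c'\ \ge\ \frac{\alpha_a\alpha_b}{\sqrt{2\sin\varphi_c}} .
\end{equation}
\end{proposition}

\noindent{\bf Proof.}
{\it Step 1: the perturbation.} In Fermi coordinates $(t,y)$ along $\gamma_a$ take the Gaussian beam ([R])
$$z_a=h^{-1/4}\alpha_a(t)k(t)\chi(y)\exp\bigl(i\omega_a(t+\Gamma(t)y^2/2)/h\bigr).$$
Here $\Gamma'+\Gamma^2+K=0$, $\operatorname{Im}\Gamma>0$, $k'=-\Gamma k/2$, $\chi$ is a cutoff, and $k$ is normalized so that $\int|z_a|^2dy\to\alpha_a(t)^2$. Then $w_a=\sqrt2\operatorname{Re}z_a$ is a quasimode with $\|w_a\|^2\to\int\alpha_a^2$ and $\|Dw_a\|^2\to\int\alpha_a'^2$.

For an edge, $z_a\bar z_b$ is a wave packet of width $h^{1/2}$ and frequency $\omega_c$, with squared norm tending to $\alpha_a^2\alpha_b^2/\sin\varphi_c$. Let $w_c$ be its real part, normalized in $L^2$. Since $w_aw_b=\operatorname{Re}z_a\bar z_b+\operatorname{Re}z_az_b$, the integral $\int w_aw_bw_c$ tends to the right side of \eqref{triple}. Each of the functions $w_a,w_c$ satisfies $(h^2\Delta-\omega^2)^kw=O(h^{k/2})$ in every $H^s_h$, with its own frequency $\omega$. Put
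$$g_h=e^ug_0,\qquad u=\eps\Bigl(\sum_aw_a+h^{2/3}\sum_cw_c\Bigr),\qquad\eps=h^N .$$
We fix $N\ge30$, depending only on the given neighborhood, so large that $g_h$ lies in it for small $h$. By density there are $g_h'=e^{u'}\hat g_h\in\cB$ with $|a_j(g_h')-a_j(g_h)|\le e^{-1/h}$ for all $j\le1/h$. By Lemma \ref{crude},
\begin{equation}\label{apriori}
\|u'\|_{H^j}\le C_j(1+\eps h^{-j})\qquad\text{for all }j .
\end{equation}
For small $h$ the constants do not depend on the envelopes, because $\lim\|w_a\|^2\le2/W_a$. A subsequence satisfies the assumptions of section 3. Write $\Delta'$ for the Laplacian of $g'_h$.

{\it Step 2: the frequencies of $u'$.} Let $P$ be a polynomial divisible by $\lambda^N$. Apply Lemma \ref{crude} to the monomials of $P^2$ and use \eqref{apriori}. This gives
\begin{equation}\label{mom}
\|P(h^2\Delta')u'\|^2=\|P(h^2\Delta_{g_0})u\|^2+O(\eps^2h^2),
\end{equation}
again with a constant independent of the envelopes.

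For each beam or edge $e$ let $P_e$ be the multiple of $\lambda^N\prod_{e'\ne e}(\lambda-\omega_{e'}^2)^3$ with $P_e(\omega_e^2)=1$. Choose disjoint intervals about the points $\omega_e^2$ on which $P_e^2\ge1-\eta/2$. Define $\eps w_a'$ and $\eps h^{2/3}w_c'$ to be the spectral projections of $u'$, for $h^2\Delta'$, to these intervals. Now use \eqref{mom} with $P=P_e$ and with $P=(\lambda-\omega_e^2)P_e$. The other frequencies contribute $O(\eps^2h^3)$ to the right side. We obtain
$$(1-\eta/2)\,\cE_{W_a}(w'_a)\le1+C/W_a,\qquad(1-\eta/2)\limsup\|w_c'\|^2\le1,$$
and $h^{4/3}\|(h^2\Delta'-\omega_c^2)w_c'\|^2=O(h^2)$. For large $W_0$ this proves everything except \eqref{triple}.

{\it Step 3: a slowly varying background.} Let $U$ be the spectral projection of $u'$ to a small fixed interval $[0,\sigma]$. Use \eqref{mom} with $P=\lambda^n\prod_e(\lambda-\omega_e^2)^3$, $n\ge N$. It shows that $\|(h^2\Delta')^nU\|=O(\eps h)$ and that, in every $H^s_h$,
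$$u'-U=\eps\Bigl(\sum w_a'+h^{2/3}\sum w_c'+O(h)\Bigr).$$
In particular $U$ is bounded in $H^N$. Let $\hat\Delta$ be the Laplacian of $\hat g_h$. By Moser's estimates,
$$\|\Delta'^nU-e^{-nu'}\hat\Delta^nU\|\le C(1+\|U\|_{H^{2n-1}}+\|u'\|_{H^{2n-2}}).$$
Together with \eqref{apriori} and interpolation, this gives $h^{2n}\|U\|_{H^{2n}}=O(\eps h)$ for all $n\ge N$.

Put $\theta=1/(100N)$ and $\bar u=\chi(h^{2-2\theta}\hat\Delta)U$, where $\chi\in C_c^\infty(\R)$ equals $1$ near $0$. Then $U-\bar u=O(\eps h^{1-2N\theta})$ in every $H^s_h$, and
$$|\partial^\alpha\bar u|\le C_\alpha h^{-(1-\theta)\max(|\alpha|-2,0)} .$$
Thus $g_h'=(1+v')\bar g$, where $\bar g=e^{\bar u}\hat g_h$ satisfies the hypothesis of Lemma \ref{pos}, and
\begin{equation}\label{dec}
v'=\eps\Bigl(\sum w_a'+h^{2/3}\sum w_c'+w_0'\Bigr),\qquad w_0'=O(h^{0.98})\text{ in every }H^s_h .
\end{equation}
Likewise $g_h=(1+v)g_0$, where $v=e^u-1$ has the form \eqref{dec} without primes.

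{\it Step 4: the quadratic term.} Fix an edge, put $L=400N^2$, and take $p$ from Lemma \ref{poly}. Expand $A_p(g'_h)$ about $\bar g$. The terms of degree $0$ and $1$ in $v'$ are $O(h^{4L\theta})$. Indeed, $p$ is divisible by $\lambda^{2L}$, and in the linear term all derivatives can be moved off $v'$. The remainder after degree $3$ is $O(\eps^4h^{-4})$. By Lemma \ref{pos}, $A_p^{(2)}(v')\ge-C\eps^4$.

For $g_h$, expanded about $g_0$, the same estimates hold. Moreover $\langle p(h^2\Delta)v,v\rangle=O(\eps^2h^L+\eps^4h^{-2})$ by Step 1, so Lemma \ref{pos} gives $A^{(2)}_p(v)=O(\eps^4h^{-2})$. Since $A_p(g_h')-A_p(g_h)=O(h^\infty)$, we conclude that
\begin{equation}\label{cub}
A_p^{(3)}(v')\le A_p^{(3)}(v)+o(\eps^3h^{2/3}).
\end{equation}

{\it Step 5: the cubic term.} Insert \eqref{dec} in Theorem \ref{var}(b) and divide by $\eps^3$. We may replace the Laplacian of $\bar g$ by $\Delta'$, at a cost $O(\eps h^{-2})$. By \eqref{sogge} we have the following bounds.
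\begin{itemize}
\item Terms containing the curvature of $\bar g$ are $O(h^2h^{-1})$.
\item Terms with at most one beam factor are $O(h^{-1/2+4/3}+h^{-1+2})$.
\item Terms with two beam factors and $w_0'$ are $O(h^{-1/4+0.98})$.
\item Replacing each $h^2\Delta'$ by the corresponding $\omega^2$ costs $O(h^{1-1/4})$ in a pure term and $O(h^{2/3+1/3-1/4})$ in a mixed term.
\end{itemize}
All of these are $o(h^{2/3})$. The pure terms then vanish by the choice of $p$. By Proposition \ref{cross}, every mixed integral $\int w_a'w_b'w_c'$ is bounded, independently of $p$. Hence, for the chosen edge,
$$A_p^{(3)}(v')=\eps^3h^{2/3}\Bigl(-6\int w_a'w_b'w_c'+O(\delta)+o(1)\Bigr).$$
The same holds without primes. Use \eqref{cub}, let $h\to0$, and then let $\delta\to0$. This proves \eqref{triple}. \qed

\section{From crossing angles to curvature}
\begin{proposition}\label{jets}
Suppose that $\cP(\cB)$ is dense in a neighborhood of $g_0$, and that the curvature of $g_0$ does not vanish at $x$. Then there are a metric $g'$ in the $C^{19}$-closure of $\cB$, a point $x'\in\Sigma$ and $c\in(0,1]$ with the following property. In suitable normal coordinates, the curvature of $g_0$ at $x$ and the curvature of $c^{-2}g'$ at $x'$ have the same Taylor polynomial of degree $15$.
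\end{proposition}

\noindent{\bf Proof.}
{\it Step 1: the configuration.} For $\kappa,\nu\in(0,\pi/6)$ consider the Euclidean triangle in the upper half-plane with base $[0,1]$ and base angles $\kappa,\nu$. A polynomial whose integral over every such triangle vanishes is zero, as one sees by applying $\partial_\kappa\partial_\nu$. So we can fix distinct $\kappa_1,\dots,\kappa_k$ and distinct $\nu_1,\dots,\nu_k$ such that the integrals over the $k^2$ triangles $T^0_{ij}$ determine a polynomial of degree at most $15$.

For small $r$ let $\ell$ be a geodesic through $O=x$, and $P$ its point at distance $r$ from $O$. Draw geodesics $m_i$ through $O$ and $n_j$ through $P$ which bound with $OP$ triangles $T_{ij}$, all on one side of $\ell$, with base angles $\kappa_i,\nu_j$. We call $\ell,m_i,n_j$ the {\it main} geodesics. Any two of them cross. The angles converge as $r\to0$ to limits in $(0,\pi/3)$, if all the geodesics are oriented roughly along $\ell$. Let $\ell_*$ be a second copy of $\ell$.

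Fix a small $\eta$. In this step and the next, $C$ depends only on the $\kappa_i,\nu_j$. Put $\lceil\eta^{-2}\rceil$ beams on each main geodesic and on $\ell_*$. Join by an edge any two beams on different main geodesics. Join each beam on $\ell_*$ to those on $m_1$ and $n_1$. Choose the frequencies so that (F1)--(F4) hold for the limit angles, and hence for small $r$.

On a main geodesic take $W=\eta/r$ and an envelope close to $e^{-W|t|}$, centered at one of its crossings. Then $\alpha^2\ge1-C\eta$ at every crossing. On $\ell_*$ take $W=1/r$ and an envelope close to the extremal of \eqref{env} for the points $O$ and $P$. Then $\alpha(O)^2+\alpha(P)^2\ge1+e^{-1}-\eta$. For small $r$, Proposition \ref{transfer} applies. Let $g'$ be the limit of the metrics which it provides.

{\it Step 2: the same angles occur in $(\Sigma,g')$.} By Lemma \ref{rays}, $|\pi_a|\le1+2\eta$. Proposition \ref{cross} and \eqref{triple} give, for each edge,
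$$I_{\varphi_c}(w_a',w_b')\ge\alpha_a^2\alpha_b^2-C\eta-C\,I_{\varphi^*}(w'_a,w'_a)^{1/2},$$
where $\varphi^*$ depends on $a$ and $b$. For fixed $a$, the angles $\varphi^*$ are distinct by (F4), so the sum over $b$ of $I_{\varphi^*}(w'_a,w'_a)$ is at most $4$. Choose one beam on each geodesic at random. The expected sum of these quantities over the selected edges is at most $C\eta^2$. So for some choice the last term above is $O(\eta)$ on every selected edge.

Normalize the corresponding measures $\pi_a$ to be probability measures, and draw independent rays from them. For each pair of main geodesics, $\iota_{\varphi_c}\le1$ has mean at least $1-C\eta$. For the two edges at $\ell_*$, the sum $\iota_{\kappa_1}+\iota_{\nu_1}\le2$ has mean at least $1+e^{-1}-C\eta$. Hence there are rays $\ell',m_i',n_j',\ell_*'$ such that $\iota\ge3/4$ for all main pairs, and
$$\iota_{\kappa_1}+\iota_{\nu_1}\ge1+e^{-1}-C\eta .$$
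In particular both terms of this sum exceed $0.3$.

All the prescribed crossings therefore occur, at exactly the prescribed unoriented angles. By \eqref{env}, two crossings on a main ray are at distance at most $3r/\eta$. By \eqref{env} again, the two crossings on $\ell'_*$ are at distance at most $(1+C\eta)r$.

{\it Step 3: the shape and size of the configuration.} From now on $O$-terms may depend on $\eta$, but not on $r$. All the crossings lie in a ball of radius $O(r)$.

Consider three geodesics crossing pairwise in such a ball at angles $\varphi_1,\varphi_2\le\varphi_3$, which are bounded away from $0$ and $\pi/3$. If they are concurrent, then $\varphi_3=\varphi_1+\varphi_2$. Otherwise they bound a triangle with angle sum $\pi+O(r^2)$, so its angles are $\varphi_1,\varphi_2,\pi-\varphi_3$. In both cases the integral of the curvature over the triangle is $\varphi_1+\varphi_2-\varphi_3$. Consequently {\it corresponding triangles in $M$ and $\Sigma$ have equal total curvature.}

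The total curvature of $T_{11}$ is comparable with $r^2$. Since $K'$ is Lipschitz, $|K'|$ is bounded below on the ball, and $K'$ varies there by a factor $1+O(r)$. So triples with total curvature zero are concurrent. Thus $\ell'$ and all the $m_i'$ pass through a point $O'$, while $\ell'$ and all the $n_j'$ pass through a point $P'$. The distance $|O'P'|=cr$ is comparable with $r$.

The triangles $T'_{ij}$ have base $O'P'$ and base angles $\kappa_i,\nu_j$. They lie on one side of $\ell'$, because only one half of $m_i'$ makes the angle $\kappa_i$ with $O'P'$, and similarly for $n'_j$. The triangle bounded by $\ell_*',m_1',n_1'$ has the same angles and total curvature as $T'_{11}$. So its base has length $cr(1+O(r))$, and Step 2 gives
$$c\le1+C\eta+O(r).$$

{\it Step 4: comparison of curvatures.} Put $\tilde g=c^{-2}g'$. Identify normal coordinates of $g_0$ at $O$ and of $\tilde g$ at $O'$ so that $P,m_i$ correspond to $P',m_i'$. Let $\sigma$ be the supremum of $|K-\tilde K|$ on the disc of radius $2r$.

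In polar coordinates the metrics are $d\rho^2+F^2d\phi^2$ and $d\rho^2+\tilde F^2d\phi^2$. The Jacobi equation gives $F-\tilde F=O(r^3\sigma)$ and $\partial_\rho(F-\tilde F)=O(r^2\sigma)$. A geodesic making the angle $\vartheta$ with the radial direction satisfies $d\rho/d\phi=F\cot\vartheta$ and $d\vartheta/d\phi=-\partial_\rho F$. Since $n_j$ and $n_j'$ have the same initial data, they stay within $O(r^3\sigma)$ of each other. The equality of total curvatures now gives
$$\int_{T_{ij}}(K-\tilde K)\,dA=O(r^4\sigma).$$

Let $f(Y)$ be the Taylor polynomial of degree $15$ of $(K-\tilde K)(rY)$; the remainder is $O(r^{16})$. Then $\int_{T^0_{ij}}f=O(r^2\sigma+r^{16})$ for all $i,j$. By the choice of the triangles, $f=O(r^2\sigma+r^{16})$, and hence $\sigma=O(r^{16})$. So the Taylor coefficients of $K-\tilde K$ of order at most $15$ are $O(r)$.

Let $r\to0$ and then $\eta\to0$, using the compactness of the $C^{19}$-closure of $\cB$. The number $c$ stays away from zero because $c^2K'(O')\to K(x)$. This completes the proof. \qed

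\section{Curvature coordinates and the proof of the main theorem}
In [P1] the pair $(K,\Delta K)$ serves as a system of local coordinates on a generic surface. We need a global version which also detects scale. Put
$$J=(K,\Delta K,\dots,\Delta^7K),\qquad\mathcal F(x,c)=\bigl(c^{-2}K,c^{-4}\Delta K,\dots,c^{-16}\Delta^7K\bigr)(x).$$
Call a metric {\it regular} if $\{K=0\}$ has measure zero and $\mathcal F:M\times(0,\infty)\to\R^8$ is an injective immersion.

Regular metrics form a residual subset of $\cX$. Indeed, under a conformal change by $e^u$, the function $\Delta^kK$ changes by a nonzero multiple of $\Delta^{k+1}u$ plus terms of lower order. Hence $(J,dJ)$ is a submersive function of the jet of $u$ at a point. Failure of immersion has codimension $6$ at one point. Failure of injectivity has codimension $7$ at a pair of points. The condition $K=dK=0$ has codimension $3$. The claim follows from the multijet transversality theorem ([GG]).

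\begin{lemma}\label{glue}
Let $g_0$ be regular, and let $g'$ be a $C^{19}$ metric on a closed surface $\Sigma$ with the same area and the same $\int K^2$. Suppose that for every $x\in M$ with $K(x)\ne0$ there are $x'\in\Sigma$ and $c\in(0,1]$ as in Proposition {\em\ref{jets}}. Then $g'$ is isometric to $g_0$.
\end{lemma}

\noindent{\bf Proof.}
Let $S$ be the set of $x'\in\Sigma$ for which there are $x\in M$, $c\in(0,1]$ and a linear map $A:T_{x'}\Sigma\to T_xM$ multiplying lengths by $1/c$, such that
$$J'(x')=\mathcal F(x,c),\qquad dJ'(x')=d_x\mathcal F(x,c)\circ A .$$
Since $J$ does not vanish, $c$ is bounded below, $S$ is compact, and $\mathcal F$ is a proper embedding into $\R^8\setminus\{0\}$. Compose $J'$ with a retraction of a tubular neighborhood onto the image of $\mathcal F$, then with $\mathcal F^{-1}$ and the projection to $M$. We obtain a $C^1$ map $\Phi$, defined near $S$, with $\Phi(x')=x$ and $d\Phi=A$ on $S$.

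The Taylor polynomial of degree $15$ of the curvature in normal coordinates determines $J$ and $dJ$ at the origin. So $\Phi(S)$ contains $\{K\ne0\}$. On $S$ we have $K'=c^{-2}K\circ\Phi$, and the Jacobian of $\Phi$ is $c^{-2}$. The area formula gives
$$\int_\Sigma K'^2\ge\int_SK'^2=\int_MK(x)^2\sum_{x'\in S\cap\Phi^{-1}(x)}c(x')^{-2}\,dx\ge\int_MK^2 .$$
The two ends are equal, so almost every $x$ has a preimage in the closed set $S_1=\{c=1\}$. Hence $\operatorname{Area}(S_1)\ge\operatorname{Area}(M)=\operatorname{Area}(\Sigma)$, and $S_1=\Sigma$. Thus $\Phi:\Sigma\to M$ is a Riemannian covering. Its degree is one, because the areas are equal. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
By uniformization, every closed Riemannian surface is isometric to some $(\Sigma,e^u\hat g)$ with $\hat g$ of locally constant curvature. Up to diffeomorphism, such metrics $\hat g$ lie in countably many $C^\infty$-compact sets, since the moduli spaces are finite-dimensional and admit local slices ([EE]). So countably many bounded classes contain a copy of every closed surface.

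Let $d_L$ denote the Lipschitz distance between closed Riemannian surfaces. It may be infinite, and it vanishes only for isometric surfaces. For a bounded class $\cB$ and $n\ge1$, let $\cP_n(\cB)$ be the set of $g\in\cX$ which have the same heat invariants as some $g'\in\cB$ with $d_L(g,g')\ge1/n$. It suffices to show that every $\cP_n(\cB)$ is nowhere dense.

Suppose that $\cP_n(\cB_0)$ is dense in a nonempty open set $V_0$. Let $\mathcal O_i$ be dense open sets whose intersection consists of regular metrics. We construct $\cB_i$ and $V_i$ inductively. Split $\cB_{i-1}$ into finitely many subsets of $C^{19}$-diameter less than $1/i$. For one of them, $\cB_i$, the set $\cP_n(\cB_i)$ is dense in some nonempty open set $V_i\subset V_{i-1}$. We may assume that $\overline{V_i}\subset V_{i-1}\cap\mathcal O_i$ and that $V_i$ has diameter less than $1/i$ in a complete metric on $\cX$.

The sets $V_i$ shrink to a regular metric $g_0$, which lies in all of them. The sets $\cB_i$ shrink in $C^{19}$ to a metric $g'$ on $\Sigma$. Choose $g_i\in V_i\cap\cP_n(\cB_i)$ with partners $g_i'\in\cB_i$. Passing to the limit in $a_0$, $a_2$ and $d_L$, we see that $g_0$ and $g'$ have the same area and the same $\int K^2$, and that they are not isometric.

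On the other hand, for $x$ with $K(x)\ne0$, apply Proposition \ref{jets} to $\cB_i$ and let $i\to\infty$. Its conclusion then holds for the single metric $g'$. By Lemma \ref{glue}, $g'$ is isometric to $g_0$. This contradiction proves the theorem. \qed

\section{Metrics with equal heat invariants}
The construction is modeled on Borel's lemma: each heat invariant of high order is adjusted by its own oscillation.

\medskip
\noindent{\bf Proof of Theorem \ref{flex}.}
Take a regular metric $g_0$ in the given open set. Choose $k\ge17$ and $\rho>0$ so that, for $\|u\|_{C^k}\le\rho$, the metric $e^ug_0$ lies in this set and its map $J$ is an embedding. Choose disjoint coordinate discs $D_*$ and $D_j$, $j>k$, which miss some nonempty open set $\Omega$.

Let $u_s$, $s\in[0,1]^{k+1+d}$, be an injective linear family of functions supported in $D_*$, with $\|u_s\|_{C^k}\le\rho/2$. In $D_j$ put $u_j=\kappa_j^{1/2-j}\chi_j\cos(\kappa_jx_1)$, where $\chi_j$ is a nonzero bump function. For $t_j\in[1,3]$ consider
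$$g=\exp\Bigl(u_s+\sum_{j>k}t_ju_j\Bigr)g_0 .$$
By locality,
$$A_i(g)=A_i(g_0)+b_i(s)+\sum_jb_{ij}(t_j).$$

Let $\kappa_j\to\infty$ for a fixed $j$. Then $u_j\to0$ in $C^{j-1}$. In $b_{ij}$ the term linear in $u_j$ tends to zero, and the terms of degree $m\ge2$ are $O(\kappa_j^{2i+m(1/2-j)})$. So $b_{ij}\to0$ in $C^1[1,3]$ for $i<j$. By Theorem \ref{var}(a), $b_{jj}(t)/\kappa_j\to c_jt^2$ in $C^1[1,3]$, with $c_j>0$.

Choose the $\kappa_j$ one after another. We require $\|u_j\|_{C^{j-1}}\le2^{-j-3}\rho$, so that $g$ is smooth and lies in the open set, and $\|b_{ij}\|_{C^1}\le2^{-j}$ for $i<j$. We also take $\kappa_j$ so large that the equation $A_j(g)=A_j(g_0)+4c_j\kappa_j$ has the form
$$t_j^2=4+e_j(s,t),$$
where $|e_j|\le1$ and $e_j$ is $1$-Lipschitz in $(s,t)$ for the supremum norm. This is possible because $b_j$ and the $b_{jl}$ with $l<j$ are fixed before $\kappa_j$ is chosen.

By the contraction principle, the system has a unique solution $t(s)$, continuous in $s$. We obtain a continuous injective family $g_s$ on which all $a_j$ with $j>k$ are constant. The map $s\mapsto(a_0,\dots,a_k)(g_s)$ sends a cube of dimension $k+1+d$ to $\R^{k+1}$. By Hurewicz's theorem ([HW], Theorem VI 7), one of its fibers has dimension at least $d$.

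Finally, let $\phi$ be an isometry from $g_s$ to $g_{s'}$. For $x\in\Omega$ we have $J_{s'}(\phi(x))=J_s(x)=J_{s'}(x)$, so $\phi(x)=x$. Hence $\phi$ is the identity and $s=s'$. \qed

\section*{Appendix}
We test Theorem \ref{var} for $j=2$, where it can be compared with the exact formula
$$A_2((1+v)g)=\int\frac{(2K+\Delta\log(1+v))^2}{1+v}\,dA .$$

Let $g$ be the unit sphere, $\Delta v=\lambda v$ and $\|v\|=1$. The quadratic term of this formula is $(\lambda-2)^2$. On the other side, with $r$ the distance from $x$,
$$E_{10}=\frac13+\frac{r^2}{180}+\cdots,\qquad E_{20}(x,x)=\frac1{15},\qquad E_{11}(x,x)=\frac19 .$$
Also $(\Delta_x^\flat)^2v(x)=(\lambda^2-\frac23\lambda)v(x)$, and $\pi_{10}(2)=5$, $\pi_{20}(2)=20$, $\pi_{11}(2)=10$. Part (a) therefore gives
$$\Bigl(\lambda^2-\frac{2\lambda}3\Bigr)-10\Bigl(\frac\lambda3-\frac1{45}\Bigr)+\frac{40}{15}+\frac{10}9=(\lambda-2)^2 .$$

For a flat metric the cubic term of the exact formula is $-\int\bigl(v(\Delta v)^2+v^2\Delta^2v\bigr)$. Its symmetrized multiplier is $-\frac13\bigl(\sum\lambda_i^2+\sum_{i<k}\lambda_i\lambda_k\bigr)$. Part (b) gives $-60\int_Tq^2ds$, which is the same, because $\int_Ts_1^2s_2^2\,ds=1/180$ and $\int_Ts_1s_2s_3^2\,ds=1/360$.

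\section*{References}
\begingroup
\parindent=0pt \parskip=4pt \small

[AK] S. Agmon and Y. Kannai, On the asymptotic behavior of spectral functions and resolvent kernels of elliptic operators, Israel J. Math. 5 (1967), 1--30.

[BS] R. Ba\~nuelos and A. S\'a Barreto, On the heat trace of Schr\"odinger operators, Comm. Partial Differential Equations 20 (1995), 2153--2164.

[BV] A.O. Barvinsky and G.A. Vilkovisky, Covariant perturbation theory II, III, Nuclear Phys. B 333 (1990), 471--524.

[BGT] N. Burq, P. G\'erard and N. Tzvetkov, Bilinear eigenfunction estimates and the nonlinear Schr\"odinger equation on surfaces, Invent. Math. 159 (2005), 187--223.

[DH] K. Datchev and H. Hezari, Inverse problems in spectral geometry, arXiv:1108.5755.

[DDRO] J. DeWitt, S. Durham, J. Marshall Reber and T.A. O'Hare, A finite Livshits theorem and local length spectrum rigidity, arXiv:2609.23762.

[DK] K. Drach and V. Kaloshin, Prevalence of sparsity for negatively curved metrics, arXiv:2610.12351.

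[EE] C.J. Earle and J. Eells, A fibre bundle description of Teichm\"uller theory, J. Diff. Geom. 3 (1969), 19--43.

[G1] P. Gilkey, Invariance theory, the heat equation and the Atiyah--Singer index theorem, Publish or Perish (1984).

[G2] P. Gilkey, Leading terms in the asymptotics of the heat equation, Contemp. Math. 73 (1988), 79--85.

[GG] M. Golubitsky and V. Guillemin, Stable mappings and their singularities, Springer (1973).

[GK] V. Guillemin and D. Kazhdan, Some inverse spectral results for negatively curved 2-manifolds, Topology 19 (1980), 301--312.

[GHT] Z. Guo, X. Han and M. Tacy, $L^p$ bilinear quasimode estimates, arXiv:1503.00413.

[Ha] R. Hamilton, Three-manifolds with positive Ricci curvature, J. Diff. Geom. 17 (1982), 255--306.

[HW] W. Hurewicz and H. Wallman, Dimension theory, Princeton Univ. Press (1941).

[KSW] R. Karplus, C.M. Sommerfield and E.H. Wichmann, Spectral representations in perturbation theory I, Phys. Rev. 111 (1958), 1187--1190.

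[KLU] Y. Kurylev, M. Lassas and G. Uhlmann, Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations, Invent. Math. 212 (2018), 781--857.

[LWZ] Y. Li, Y. Wu and J. Zhou, Shortest closed geodesics on three-dimensional isospectral manifolds, arXiv:2609.28380.

[MM] H.P. McKean and P. van Moerbeke, The spectrum of Hill's equation, Invent. Math. 30 (1975), 217--274.

[OPS] B. Osgood, R. Phillips and P. Sarnak, Compact isospectral sets of surfaces, J. Funct. Anal. 80 (1988), 212--234.

[PV] F. Planchon and L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 261--290.

[P1] I. Polterovich, A commutator method for computation of heat invariants, Indag. Math. 11 (2000), 139--149.

[P2] I. Polterovich, Heat invariants of Riemannian manifolds, Israel J. Math. 119 (2000), 239--252.

[R] J. Ralston, Gaussian beams and the propagation of singularities, MAA Stud. Math. 23 (1982), 206--248.

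[Sm] H.F. Smith, Spectral cluster estimates for $C^{1,1}$ coefficients, Amer. J. Math. 128 (2006), 1069--1103.

[SZ] H.F. Smith and M. Zworski, Heat traces and existence of scattering resonances for bounded potentials, Ann. Inst. Fourier 66 (2016), 455--475.

[So] C.D. Sogge, Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds, J. Funct. Anal. 77 (1988), 123--138.

[Ta] S. Tanno, Eigenvalues of the Laplacian of Riemannian manifolds, T\^ohoku Math. J. 25 (1973), 391--403.

[Wo] S. Wolpert, The length spectra as moduli for compact Riemann surfaces, Ann. of Math. 109 (1979), 323--351.

[Ze] S. Zelditch, Survey on the inverse spectral problem, arXiv:1504.02000.

[Zw] M. Zworski, Semiclassical analysis, Amer. Math. Soc. (2012).

\endgroup
\end{document}
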